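\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A dimension-free exponent for Monge--Amp\`ere]{A dimension-free H\"older exponent for the Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J96, 35B65, 35B53, 49Q22}
\keywords{Monge--Amp\`ere equation; H\"older exponent; monotonicity formula; Liouville-type theorems; optimal transport}

\begin{abstract}
We prove that strictly convex solutions of $\lambda\le\det D^2u\le\Lambda$ are locally of class $C^{1,\alpha}$ with $\alpha=\sqrt{\lambda/\Lambda}$, in every dimension. The proof rests on an almost-monotonicity formula for second divided differences, which also bounds the growth of entire solutions. For $n\ge3$, explicit examples show that the exponent cannot be improved by more than a factor $c_n\le\sqrt6$, where $c_n\to\sqrt{e/2}$ as $n\to\infty$. Thus the optimal exponent in Caffarelli's theorem is determined up to an absolute constant. As an application, we obtain a dimension-free H\"older version of Caffarelli's contraction theorem for bounded measurable perturbations of the potentials.
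\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$ and $0<\lambda<\Lambda<+\infty$. We consider convex Alexandrov solutions of
\begin{equation}\label{MA}
\lambda\le\det D^2u\le\Lambda\quad\text{in }\Omega\subset\R^n,
\end{equation}
with no continuity assumption on the density. L.~Caffarelli \cite{C1,C3} proved that strictly convex solutions have a locally H\"older continuous gradient. This is the counterpart for \eqref{MA} of the De Giorgi--Nash theorem, and it raises the same quantitative question: how does the optimal exponent
$$
\alpha^*(n,\lambda,\Lambda):=\sup\big\{a\in(0,1]:\text{ all strictly convex solutions of \eqref{MA} are }C^{1,a}_{\rm loc}\big\}
$$
depend on the dimension and on the ratio $\Lambda/\lambda$?

X.-J.~Wang \cite{W} constructed homogeneous solutions which show that $\alpha^*\to0$ as $\Lambda/\lambda\to\infty$. In the other direction, L.~Forzani and D.~Maldonado \cite{FM} expressed an admissible exponent in terms of the engulfing constant of the sections. The usual bounds for that constant go through John's lemma and Alexandrov's estimate, and they deteriorate with $n$. More is known in the plane, where \eqref{MA} is linked to quasiconformal mappings. There the H\"older estimate goes back to E.~Heinz \cite{H}, and the sharp form of the $W^{2,1+\eps}$ estimate (see \cite{DFS}) was recently found by X.~Lu, J.~Yan, B.~Yu and Y.~Zhou \cite{LYYZ}. For $n\ge3$, to our knowledge, the rate of decay of $\alpha^*$ in $\Lambda/\lambda$ was not known. Nor was it known whether $\alpha^*$ stays away from zero when $n\to\infty$ and $\Lambda/\lambda$ is fixed.\\

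There is a parallel question at infinity. Let $k^*(n,\lambda,\Lambda)$ be the supremum of the numbers $k$ such that every solution of \eqref{MA} in $\R^n$ with $u\ge u(0)=0$ satisfies $\liminf_{|x|\to\infty}u(x)/|x|^{1+k}>0$.

For linear equations in divergence form, with ellipticity constants $\lambda$ and $L$, G.~Tortone \cite{T} studied the two questions together. In the plane he derived the least growth of entire solutions from a monotonicity formula that uses only the ellipticity bounds, and found the exponent $\sqrt{\lambda/L}$ of L.~Piccinini and S.~Spagnolo \cite{PS}. In higher dimensions he passed from global to local information by selecting the point and the scale at which a weighted H\"older quotient is largest, and he suggested that one monotone quantity should govern both exponents. (For the linear problem with $n\ge 3$, see also \cite{Gue}.)

We study the same two questions for \eqref{MA}, which is not considered in \cite{T}. Here a monotone quantity exists in all dimensions, and it shows that both $\alpha^*$ and $k^*$ lie between $\sqrt{\lambda/\Lambda}$ and $\sqrt{6\lambda/\Lambda}$ for every $n\ge3$.

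\subsection{Main results and organization of the paper}
Except in Theorem \ref{t.transport} and its proof, we write
$$
\alpha:=\sqrt{\lambda/\Lambda}.
$$
Fix a unit vector $\xi$ and write $u_\xi=\nabla u\cdot\xi$. For $\ell>0$ and $\theta\in(0,1)$ set
\begin{equation}\label{Q}
Q(x,\ell,\theta):=2\,\frac{(1-\theta)u(x)+\theta u(x+\ell\xi)-u(x+\theta\ell\xi)}{\theta(1-\theta)\ell^2}.
\end{equation}
If $u$ is smooth, $Q$ is an average of $u_{\xi\xi}$ on the segment $[x,x+\ell\xi]$, and it extends smoothly to $\theta\in[0,1]$. Our main tool is the following formula.

\begin{theorem}\label{t.mono}
Let $D\subset\R^n$ be compact, let $\ell_0>0$, and let $u$ be a smooth convex solution of \eqref{MA} in a neighborhood of $D':=D+[0,\ell_0]\xi$. Let $\omega=Bu+L$, with $B\ge0$ constant and $L$ affine. Assume that
$$
\omega\ge1\ \text{ in }D,\qquad|\omega_\xi|\le G\ \text{ in }D',\qquad G\ell_0<1/2.
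$$
Then the function
$$
\Phi(\ell):=e^{(n+1)G\ell}\,\ell^{1-\alpha}\max_{x\in D,\ \theta\in[0,1]}\frac{Q(x,\ell,\theta)}{\omega(x)}
$$
is non-decreasing on every interval $I\subset(0,\ell_0]$ such that, for each $\ell\in I$, the maximum is attained at some interior point $x$ of $D$.
\end{theorem}

The weight $\omega$ serves only to localize. For instance, if $D^2u$ is periodic one can take $\omega\equiv1$ and $G=0$, and then $\ell^{1-\alpha}\max Q$ is itself monotone. The dimension enters only through the factor $e^{(n+1)G\ell}$, which does not affect the exponent.

We call $u\in C(\overline\Omega)$ a \emph{normalized solution} if $\Omega$ is open and convex, $B_1\subset\Omega\subset B_n$, $u$ solves \eqref{MA}, and $u=0$ on $\partial\Omega$. We set $\Omega_r:=\{x\in\Omega:\dist(x,\partial\Omega)\ge r\}$.

\begin{theorem}\label{t.reg}
Every normalized solution satisfies
$$
\|u\|_{C^{1,\alpha}(\Omega_r)}\le C(n,\lambda,\Lambda,r)\quad\text{for all }r>0,\qquad\text{with }\alpha=\sqrt{\lambda/\Lambda}.
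$$
Consequently, every strictly convex solution of \eqref{MA} belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$.
\end{theorem}

By affine invariance, the same exponent gives a Liouville-type statement.

\begin{proposition}\label{p.liou}
Let $u$ solve \eqref{MA} in $\R^n$, with $u\ge u(0)=0$. Then there are $c,C>0$, depending on $u$, such that
$$
c\,|x|^{1+\sqrt{\lambda/\Lambda}}\le u(x)\le C\,|x|^{1+\sqrt{\Lambda/\lambda}}\quad\text{for }|x|\ge1.
$$
\end{proposition}

For $n\ge3$ these results are optimal up to the factor
$$
c_n:=\left(\frac{n(n-1)^{n-1}}{2(n-2)^n}\right)^{1/2},
$$
which decreases from $c_3=\sqrt6$ to $\sqrt{e/2}=1.165\ldots$

\begin{theorem}\label{t.ex}
Let $n\ge3$ and $\gamma>1$. There is a strictly convex function $u\in C^1(\R^n)$, with $u\ge u(0)=0$, that solves \eqref{MA} in $\R^n$ for some $\lambda,\Lambda$ and satisfies
$$
\frac\Lambda\lambda\le\min\{c_n^2\gamma^2,\gamma^4\},\qquad u(0,\dots,0,x_n)=\frac{\gamma}{\gamma+1}|x_n|^{1+1/\gamma}.
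$$
\end{theorem}

\begin{corollary}\label{c.main}
For every $n\ge3$ and $0<\lambda<\Lambda$,
$$
\sqrt{\frac\lambda\Lambda}\ \le\ \alpha^*(n,\lambda,\Lambda)\ \le\ \min\left\{c_n\sqrt{\frac\lambda\Lambda},\ \Big(\frac\lambda\Lambda\Big)^{1/4}\right\},
$$
and the same bounds hold for $k^*(n,\lambda,\Lambda)$.
\end{corollary}

\begin{remark}
Uniformly in $n\ge3$, $\lambda$ and $\Lambda$, Corollary \ref{c.main} determines $\alpha^*$ within a factor $\sqrt6$, and $1-\alpha^*$ within a factor $2$. We do not determine the exact value of $\alpha^*$, and we make no claim of optimality for $n=2$.
\end{remark}

In a global setting the constants can be made dimension-free as well. Caffarelli's contraction theorem \cite{C4} states that the Brenier map from $e^{-V}dx$ to $e^{-W}dx$ is $1$-Lipschitz if $D^2V\le{\rm Id}\le D^2W$. Lipschitz bounds under certain regular perturbations are proved in \cite{CFJ}. We allow perturbations that are merely bounded.

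\begin{theorem}\label{t.transport}
Let $\mu=e^{-V-F_1}dx$ and $\nu=e^{-W-F_2}dx$ be probability measures on $\R^n$. Assume that $V,W\in C^2(\R^n)$ satisfy $D^2V\le{\rm Id}\le D^2W$, and that $F_1,F_2$ are measurable with $\osc F_1+\osc F_2\le\beta$ for some $\beta>0$. Set $\alpha:=e^{-\beta/2}$. Then the Brenier map $\mathcal T$ from $\mu$ to $\nu$ satisfies
$$
|\mathcal T(x)-\mathcal T(y)|\le28\max\big\{|x-y|,\ \beta^{\frac{1-\alpha}2}|x-y|^\alpha\big\}\quad\text{for all }x,y\in\R^n.
$$
\end{theorem}

\begin{remark}
Maximum principles for functions of several points are classical; see \cite{Kor,IL,AC}. For the Monge--Amp\`ere equation, centered second differences were used by Caffarelli \cite{C4}, and by A.~Kolesnikov \cite{Kol} to obtain dimension-free estimates under smoothness and convexity assumptions on the potentials (see also \cite{GS}). At a maximum of a centered difference, the Hessian at the midpoint dominates the mean of the Hessians at the endpoints. This alone is compatible with \eqref{MA} at every scale.

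The new point is to let the intermediate point move, with the normalization \eqref{Q}. This adds a rank-one term to the matrix inequality. As in \cite{PS,T}, the square root in the exponent then comes from the inequality between arithmetic and geometric means. The examples of Theorem \ref{t.ex} follow the anisotropic scaling and the two-piece structure of those in \cite{W}.
\end{remark}

Section \ref{s.prel} collects known facts and a lemma on quadratic forms. Theorem \ref{t.mono} is proved in Section \ref{s.mono}. In Section \ref{s.reg} we deduce Theorem \ref{t.reg}, Proposition \ref{p.liou} and Theorem \ref{t.transport}. Section \ref{s.ex} contains the proofs of Theorem \ref{t.ex} and Corollary \ref{c.main}.

\section{Preliminary results}\label{s.prel}
\subsection{Alexandrov solutions}
A convex function $u$ solves \eqref{MA} if $\lambda|E|\le|\partial u(E)|\le\Lambda|E|$ for every Borel set $E\subset\Omega$. If $\mathcal A$ is an invertible affine map, then $|\det\mathcal A|^{2/n}u\circ\mathcal A^{-1}$ is again a solution. By John's lemma, any solution with affine boundary values on a bounded convex domain can therefore be normalized.

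Besides the comparison principle, we use the following results of Alexandrov and Caffarelli \cite{C1,C2,C3}; see \cite[Chapters 2 and 4]{F} and \cite{Gut}.

\begin{proposition}\label{p.known}
Let $u$ be a normalized solution, with $\det D^2u=f$.
\begin{enumerate}
\item[(i)] One has $c\le|\min u|\le C$ and $|u(x)|\le C\dist(x,\partial\Omega)^{1/n}$, with $c,C>0$ depending only on $n,\lambda,\Lambda$.
\item[(ii)] The function $u$ is $C^1$ and strictly convex in $\Omega$. For every $r>0$ there are $c_0,C_0>0$ and $N\ge2$, depending only on $n,\lambda,\Lambda,r$, such that for $x,y\in\Omega_r$
\begin{equation}\label{sc}
|\nabla u(x)|\le C_0,\qquad u(y)-u(x)-\nabla u(x)\cdot(y-x)\ge c_0|y-x|^N.
\end{equation}
\item[(iii)] Let $f_j\in C^\infty(\R^n)$ satisfy $\lambda\le f_j\le\Lambda$ and $f_j\to f$ in $L^1(\Omega)$. Then the Alexandrov solutions of $\det D^2u_j=f_j$ in $\Omega$, $u_j=0$ on $\partial\Omega$, are smooth in $\Omega$ and converge uniformly to $u$.
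\end{enumerate}
\end{proposition}

We shall also use an elementary fact. If $u$ is convex and $C^1$, and $|y-x|=r$, then
\begin{equation}\label{grad}
|\nabla u(y)-\nabla u(x)|\le\frac1r\max_{|h|\le2r}\big(u(x+h)-u(x)-\nabla u(x)\cdot h\big).
\end{equation}
Indeed, let $v\ge0$ be $u$ minus its tangent plane at $x$. Then $r\,\nabla v(y)\cdot\xi\le v(y+r\xi)$ for every unit vector $\xi$.

\subsection{Divided differences}
Let $u$ be smooth with $D^2u>0$. By Taylor's formula,
\begin{equation}\label{peano}
Q(x,\ell,\theta)=\int_0^1k_\theta(s)\,u_{\xi\xi}(x+s\ell\xi)\,ds,\qquad k_\theta(s)=2\min\Big\{\frac s\theta,\frac{1-s}{1-\theta}\Big\},
\end{equation}
with $k_0(s)=2(1-s)$ and $k_1(s)=2s$. Since $0\le k_\theta\le2$, we have
\begin{equation}\label{Qbound}
0<Q(x,\ell,\theta)\le\frac2\ell\big(u_\xi(x+\ell\xi)-u_\xi(x)\big).
\end{equation}
Moreover,
\begin{equation}\label{Qzero}
u(x+\ell\xi)-u(x)-\ell u_\xi(x)=\tfrac12\ell^2Q(x,\ell,0).
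\end{equation}
Let $q(t_0,t_1,t_2)$ be twice the second divided difference of $t\mapsto u(x+t\xi)$. By the Hermite--Genocchi formula, $q$ is smooth and symmetric in its three arguments, also where they coincide. Since $Q(x+t\xi,\ell,\theta)=q(t,t+\theta\ell,t+\ell)$, we get
\begin{equation}\label{qi}
\partial_\xi Q=q_0+q_1+q_2,\qquad\partial_\theta Q=\ell q_1,\qquad\partial_\ell Q=\theta q_1+q_2,
\end{equation}
where $q_i:=\partial_{t_i}q(0,\theta\ell,\ell)$.

\subsection{Quadratic forms}
For a symmetric matrix $M$ we write $M[v]:=Mv\cdot v$. The next lemma is the source of the exponent.

\begin{lemma}\label{l.alg}
Let $M,Z$ be symmetric matrices with $M>0$. Let $A>0$, $a<1$ and $b\in\R^n$ satisfy $b\cdot\xi=\frac{1+a}2A$. Assume that
\begin{equation}\label{form}
M[v]+2\tau\,b\cdot v+A\tau^2\le Z[v+\tau\xi]\quad\text{for all }v\in\R^n,\ \tau\in\R.
\end{equation}
Then $a>0$ and $\det M\le a^2\det Z$.
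\end{lemma}

\begin{proof}
Set $m:=M[\xi]$, $c:=aA-m$ and $g:=b-M\xi$. With $v=w-\tau\xi$, inequality \eqref{form} becomes
$$
M[w]+2\tau\,g\cdot w-c\tau^2\le Z[w]\quad\text{for all }w\in\R^n,\ \tau\in\R.
$$
The choice $w=0$ gives $c\ge0$, and hence $a>0$. Moreover $g\cdot\xi=\frac{1-a}2A+c>0$. Taking $w=\xi$ and $\tau\to+\infty$, we see that $c>0$.

Maximizing in $\tau$ gives $Z\ge M+c^{-1}g\otimes g$. By the Cauchy--Schwarz inequality,
$$
\frac{\det Z}{\det M}\ge1+\frac{M^{-1}[g]}c\ge1+\frac{(g\cdot\xi)^2}{mc}.
$$
Finally, $A=(m+c)/a$, so
$$
g\cdot\xi=\frac{(1-a)m+(1+a)c}{2a}\ge\frac{\sqrt{(1-a^2)mc}}a.
$$
Therefore $\det Z/\det M\ge1+(1-a^2)/a^2=a^{-2}$.
\end{proof}

\section{The monotonicity formula}\label{s.mono}
We first estimate $\partial_\ell Q$ at a maximum point. No equation is needed for this step.

\begin{lemma}\label{l.max}
Fix $\ell>0$ and $\delta\in[0,1/2)$. Let $u$ be smooth, with $D^2u>0$, near the segment $[x,x+\ell\xi]$. Let $\omega=Bu+L$, with $B\ge0$ and $L$ affine. Assume that $\omega(x)\ge1$ and that $\ell|\omega_\xi|\le\delta$ on the segment. Suppose that $(x,\theta)$ is a local maximum point of $Q(\cdot,\ell,\cdot)/\omega$ relative to $\R^n\times[0,1]$. Define $a\in\R$ by
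$$
\ell\,\partial_\ell Q(x,\ell,\theta)=(a-1)\,Q(x,\ell,\theta),
$$
and let $X,Y,Z$ be the Hessians of $u$ at $x$, $y:=x+\ell\xi$ and $z:=x+\theta\ell\xi$.

If $a<1-\delta$, then $\theta\in(0,1)$ and
\begin{equation}\label{key}
a+\delta\ge(1-2\delta)^{n/2}\left(\frac{(\det X)^{1-\theta}(\det Y)^\theta}{\det Z}\right)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Set $A:=Q(x,\ell,\theta)>0$ and $\kappa:=\ell\omega_\xi(x)/\omega(x)$, so that $|\kappa|\le\delta$. Maximality in $x$ gives
\begin{equation}\label{first}
\ell\,\partial_\xi Q=\kappa A.
\end{equation}

\noindent\emph{Step 1: the endpoints.} We use \eqref{qi} and the symmetry of $q$. If $\theta=0$, then $q_0=q_1\le0$. By \eqref{first}, $\ell\partial_\ell Q=\ell q_2\ge\kappa A$, so $a\ge1-\delta$. If $\theta=1$, then $q_2=q_1\ge0$, so $\partial_\ell Q\ge0$ and $a\ge1$. Both cases are excluded, and thus $\theta\in(0,1)$.

\smallskip
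\noindent\emph{Step 2: first order conditions.} We differentiate the identity
$$
(1-\theta)u(x)+\theta u(x+\ell\xi)-u(x+\theta\ell\xi)=\tfrac12\theta(1-\theta)\ell^2Q
$$
in $\ell$, and then in $x$ along $\xi$. This gives
\begin{align*}
u_\xi(y)-u_\xi(z)&=\tfrac12(1-\theta)(1+a)\ell A,\\
(1-\theta)u_\xi(x)+\theta u_\xi(y)-u_\xi(z)&=\tfrac12\theta(1-\theta)\kappa\ell A.
\end{align*}
Subtracting and dividing by $(1-\theta)\ell$, we find
\begin{equation}\label{slope}
\frac{u_\xi(y)-u_\xi(x)}\ell=\frac{1+a-\theta\kappa}2A.
\end{equation}

\noindent\emph{Step 3: second order conditions.} The function
$$
H(x',\theta'):=(1-\theta')u(x')+\theta'u(x'+\ell\xi)-u(x'+\theta'\ell\xi)-\frac{A\ell^2}2\theta'(1-\theta')\frac{\omega(x')}{\omega(x)}
$$
is non-positive near $(x,\theta)$ and vanishes at that point. Hence the second derivative of $s\mapsto H(x+sv,\theta+s\tau/\ell)$ at $s=0$ is non-positive. Since $D^2\omega(x)=BX$, this is exactly \eqref{form}, with
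\begin{gather*}
M:=(1-\theta)(1-\eps)X+\theta Y,\qquad\eps:=\frac{\theta B\ell^2A}{2\omega(x)},\\
b:=\frac{\nabla u(y)-\nabla u(x)}\ell-\frac{A\ell}2(1-2\theta)\frac{\nabla\omega(x)}{\omega(x)}.
\end{gather*}
By \eqref{Qbound},
$$
0\le\eps\le B\ell\big(u_\xi(y)-u_\xi(x)\big)=\ell\big(\omega_\xi(y)-\omega_\xi(x)\big)\le2\delta.
$$
Thus $M\ge(1-2\delta)\big((1-\theta)X+\theta Y\big)>0$, and the concavity of $\log\det$ gives
$$
\det M\ge(1-2\delta)^n(\det X)^{1-\theta}(\det Y)^\theta.
$$
By \eqref{slope} we have $b\cdot\xi=\frac{1+a'}2A$, where $a':=a-(1-\theta)\kappa\le a+\delta<1$. Lemma \ref{l.alg} yields $a'\ge(\det M/\det Z)^{1/2}$, and \eqref{key} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.mono}]
Let $\ell\in I$ with $\ell<\sup I$, and let $(x,\theta)$ be a maximum point with $x$ in the interior of $D$. We apply Lemma \ref{l.max} with $\delta=G\ell$. Either $a\ge1-\delta$, or, by \eqref{MA} and Bernoulli's inequality,
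$$
a+\delta\ge(1-2\delta)^{n/2}\alpha\ge\alpha-n\delta.
$$
In both cases $a\ge\alpha-(n+1)G\ell$.

Keep $(x,\theta)$ fixed and set $\varphi(s):=e^{(n+1)Gs}s^{1-\alpha}Q(x,s,\theta)/\omega(x)$. Then $\varphi\le\Phi$, $\varphi(\ell)=\Phi(\ell)$ and
$$
\frac{\varphi'(\ell)}{\varphi(\ell)}=(n+1)G+\frac{a-\alpha}\ell\ge0.
$$
So the lower right Dini derivative of $\Phi$ at $\ell$ is non-negative. Since $\Phi$ is continuous, it is non-decreasing on $I$.
\end{proof}

\section{H\"older regularity and growth at infinity}\label{s.reg}
To apply Theorem \ref{t.mono} we must keep the maximum away from $\partial D$. As in \cite{T}, we center the argument at a point where a weighted H\"older quotient is largest.

\begin{proof}[Proof of Theorem \ref{t.reg}]
By Proposition \ref{p.known}(iii) we may assume that $u$ is smooth in $\Omega$. Fix $\bar x\in\Omega_r$ and a unit vector $\xi$. We claim that
\begin{equation}\label{claim}
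u(\bar x+\ell\xi)-u(\bar x)-\ell u_\xi(\bar x)\le C\ell^{1+\alpha}\quad\text{for }0<\ell\le r/4.
\end{equation}
Here and below, constants depend only on $n,\lambda,\Lambda,r$. Replace $u$ by $(4/r)^2u(\bar x+rx/4)$. The new function is a smooth solution near $\overline{B_2}$. It satisfies \eqref{sc} on $\overline{B_2}$, with constants that we still call $c_0,C_0,N$. For $x\in\overline{B_1}$ set
$$
S(x):=\sup\big\{\ell^{1-\alpha}Q(x,\ell,\theta):\ 0<\ell\le1,\ \theta\in[0,1]\big\}.
$$
Since $u$ is smooth and $\alpha<1$, the supremum is attained, and $S$ is positive and continuous. By \eqref{Qzero}, the claim follows once we show that $S(0)\le C$.

\smallskip
\noindent\emph{Step 1: choice of the point and of the weight.} Let $x_0\in B_1$ maximize $(1-|x|)^NS(x)$, and set
$$
S_0:=S(x_0),\qquad\rho:=\frac{1-|x_0|}2,\qquad D:=\overline{B_\rho(x_0)}.
$$
Then $S\le2^NS_0$ in $D$. Define
$$
\omega(x):=1+B\big(u(x)-u(x_0)-\nabla u(x_0)\cdot(x-x_0)\big),\qquad B:=\frac{2^{N+2}}{c_0\rho^N}.
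$$
We have $\omega\ge1$ and $\omega(x_0)=1$. By \eqref{sc}, $\omega\ge2^{N+2}$ on $\partial D$. The hypotheses of Theorem \ref{t.mono} hold with
$$
G:=\max\{1,2C_0B\},\qquad\ell_0:=\frac1{(n+1)G}\ge c\rho^N.
$$
For $x\in\partial D$, $\theta\in[0,1]$ and $\ell\le\ell_0$, we then have
\begin{equation}\label{bdry}
e^{(n+1)G\ell}\ell^{1-\alpha}\frac{Q(x,\ell,\theta)}{\omega(x)}\le\frac e4S_0<S_0.
\end{equation}

\noindent\emph{Step 2: passing to the scale $\ell_0$.} By \eqref{Qbound} and \eqref{sc},
\begin{equation}\label{crude}
\ell^{1-\alpha}Q(x,\ell,\theta)\le4C_0\ell^{-\alpha}\quad\text{for }x\in\overline{B_1},\ \ell\le1.
\end{equation}
Let $\ell_1$ be a length at which $S(x_0)$ is attained. If $\ell_1\ge\ell_0$, then $S_0\le4C_0\ell_0^{-\alpha}$.

Otherwise $\Phi(\ell_1)\ge S_0$. Let $I$ be the connected component of $\{\ell\in(0,\ell_0]:\Phi(\ell)>eS_0/4\}$ that contains $\ell_1$. By \eqref{bdry}, for $\ell\in I$ the maximum is attained in the interior of $D$, so $\Phi$ is non-decreasing on $I$. By continuity, $I\supset[\ell_1,\ell_0]$. Using \eqref{crude}, we obtain
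$$
S_0\le\Phi(\ell_1)\le\Phi(\ell_0)\le4eC_0\ell_0^{-\alpha}.
$$
In both cases $S_0\le C\rho^{-N\alpha}\le C\rho^{-N}$. Hence $S(0)\le(2\rho)^NS_0\le C$, which proves \eqref{claim}.

\smallskip
\noindent\emph{Step 3: conclusion.} We return to the original function. By \eqref{claim} and \eqref{grad}, $|\nabla u(x)-\nabla u(y)|\le C|x-y|^\alpha$ for $x,y\in\Omega_r$ with $|x-y|\le r/8$. For the other pairs we use the gradient bound in \eqref{sc}.

Finally, let $u$ be any strictly convex solution, and let $L$ be a supporting affine function at a given point. For small $h>0$ the set $\{u<L+h\}$ is compactly contained in $\Omega$, and we apply the estimate to the normalization of $u-L-h$ on this set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.liou}]
Let $h>0$, and let $E$ be an ellipsoid contained in $\{u<h\}$. Compare $u$ with the convex quadratic polynomial that equals $h$ on $\partial E$ and has Hessian determinant $\lambda$. Since $u\ge0$, this gives $|E|\le Ch^{n/2}$. Hence the open convex set $\{u<h\}$ is bounded. By Proposition \ref{p.known}(ii), $u$ is $C^1$ and strictly convex. In particular $u>0$ away from the origin.

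Fix $x\ne0$ and set $h:=u(x)$. Let $v=|\det\mathcal A|^{2/n}(u-h)\circ\mathcal A^{-1}$ be the normalization of $u-h$ on $\{u<h\}$. By Proposition \ref{p.known}(i), $|\min v|\ge c$, and the minimum point $\mathcal A(0)$ has distance at least $c$ from the boundary. We also have $|\mathcal A(tx)-\mathcal A(0)|\le2nt$. Theorem \ref{t.reg} therefore gives
$$
\frac{u(tx)}{u(x)}=\frac{v(\mathcal A(tx))-\min v}{|\min v|}\le Ct^{1+\alpha}\quad\text{for }0<t\le t_0,
$$
with $C$ and $t_0$ depending only on $n,\lambda,\Lambda$. Taking $t=1/|x|$, we get $u(x)\ge C^{-1}|x|^{1+\alpha}\min_{\partial B_1}u$ for $|x|\ge1/t_0$. The lower bound follows.

In particular $u$ is superlinear. So its Legendre transform $u^*$ is finite, $u^*\ge u^*(0)=0$, and $\nabla u^*=(\nabla u)^{-1}$. Thus $u^*$ solves \eqref{MA} in $\R^n$ with the constants $1/\Lambda$ and $1/\lambda$. By the first part, $u^*(p)\ge c|p|^{1+\alpha}-c$ in $\R^n$. Transforming back gives the upper bound.
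\end{proof}

For optimal maps no weight is needed, and so the dimension does not appear at all.

\begin{proof}[Proof of Theorem \ref{t.transport}]
\emph{Step 1: approximation.} As in \cite{C4}, we mollify $V,W,F_1,F_2$, restrict $\nu$ to a large ball $B_R$, and renormalize both measures. The bounds on the Hessians and on the oscillations are preserved, and the new measures converge in total variation to $\mu$ and $\nu$.

Suppose that the corresponding Brenier maps satisfy the estimate. By tightness they are locally bounded, uniformly along the approximation. So a subsequence converges locally uniformly to the gradient of a convex function that pushes $\mu$ forward to $\nu$. This limit is $\mathcal T$ by uniqueness \cite{M}. It is thus enough to treat the approximating problems.

For these, $\mathcal T=\nabla u$ is a smooth diffeomorphism of $\R^n$ onto $B_R$ (see \cite{CF}), and
\begin{equation}\label{OT}
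\log\det D^2u=-V-F_1+W(\nabla u)+F_2(\nabla u)+\text{const}.
\end{equation}
Suppose that $|x_j|\to\infty$, $x_j/|x_j|\to\eta$ and $\nabla u(x_j)\to p$. The monotonicity of $\nabla u$ gives $(p-p')\cdot\eta\ge0$ for all $p'\in B_R$, and so $p=R\eta$. By \eqref{Qbound}, it follows that $Q(x,\ell,\theta)\to0$ as $|x|\to\infty$, uniformly in $\theta$ and locally uniformly in $\ell>0$. Hence, for fixed $\xi$, the maximum
$$
A(\ell):=\max_{x\in\R^n,\ \theta\in[0,1]}Q(x,\ell,\theta)
$$
is attained and is continuous in $\ell$.

Let $\theta\in(0,1)$ and let $x$ maximize $Q(\cdot,\ell,\theta)$. In the notation of Lemma \ref{l.max}, we have $\nabla u(z)=(1-\theta)\nabla u(x)+\theta\nabla u(y)$. Therefore \eqref{OT} and the assumptions give
\begin{equation}\label{star}
\log\frac{\det Z}{(\det X)^{1-\theta}(\det Y)^\theta}\le\beta+\frac{\theta(1-\theta)}2\big(\ell^2-|\nabla u(y)-\nabla u(x)|^2\big).
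\end{equation}

\noindent\emph{Step 2: large scales.} This step is the argument of \cite{C4,Kol}. Let $\ell\ge\sqrt\beta$. At a maximum point of $Q(\cdot,2\ell,1/2)$ we have $Z\ge(X+Y)/2$, so the left-hand side of \eqref{star} is non-negative. Applying \eqref{star} with length $2\ell$, we get $|\nabla u(y)-\nabla u(x)|^2\le4\ell^2+8\beta\le12\ell^2$. By \eqref{Qbound}, $Q(\cdot,2\ell,1/2)\le\sqrt{12}$ in $\R^n$.

Since $k_{1/2}\ge1$ on $[1/4,3/4]$, it follows from \eqref{peano} and \eqref{Qbound} that, for all $x$ and $\theta$,
$$
Q(x,\ell,\theta)\le4\,Q\big(x-\tfrac\ell2\xi,2\ell,\tfrac12\big)\le4\sqrt{12}<14.
$$

\noindent\emph{Step 3: small scales.} Suppose that $A(\ell)\ge2$. We apply Lemma \ref{l.max} at a maximum point, with $\omega\equiv1$ and $\delta=0$. By \eqref{Qbound}, $|\nabla u(y)-\nabla u(x)|\ge\ell$. So either $a\ge1$, or \eqref{key} and \eqref{star} give $a\ge e^{-\beta/2}=\alpha$.

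As in the proof of Theorem \ref{t.mono}, we conclude that $\ell^{1-\alpha}\max\{A(\ell),2\}$ is non-decreasing on $(0,\infty)$. Together with Step 2, this gives
$$
A(\ell)\le14\max\big\{1,(\sqrt\beta/\ell)^{1-\alpha}\big\}\quad\text{for all }\ell>0.
$$
Since $\xi$ is arbitrary, \eqref{Qzero} yields
$$
u(x+h)-u(x)-\nabla u(x)\cdot h\le7\max\big\{|h|^2,\beta^{\frac{1-\alpha}2}|h|^{1+\alpha}\big\}.
$$
The result now follows from \eqref{grad}.
\end{proof}

\section{Optimality in dimension $n\ge3$}\label{s.ex}
We construct the examples through their partial Legendre transform in the last variable.

\begin{proof}[Proof of Theorem \ref{t.ex}]
Write $x=(x',x_n)$ and $r=|x'|$, and set
$$
d:=n-1\ge2,\qquad\sigma:=\frac{\gamma-1}d,\qquad T:=\frac{\gamma-1}{\gamma+1}\in(0,1),\qquad t:=\frac Td.
$$
Note that $\gamma+1-\sigma=(\gamma+1)(1-t)>0$.

\smallskip
\noindent\emph{Step 1: the partial Legendre transform.} Define $P=P(r)\ge0$ by
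\begin{equation}\label{P}
P^{\gamma+1-\sigma}=\frac{\gamma+1}{2d}\,r^2.
\end{equation}
For $(x',p)\in\R^d\times\R$, let
$$
\psi(x',p):=
\begin{cases}
\dfrac{|p|^\sigma r^2}2-\dfrac{|p|^{\gamma+1}}{\gamma+1}&\text{if }|p|\ge P(r),\\[3mm]
\dfrac{d\,P^{\gamma+1}-P^{\gamma-1}p^2}{\gamma+1}&\text{if }|p|\le P(r).
\end{cases}
$$
On $\{p=P(r)\}$ both expressions equal $\frac{d-1}{\gamma+1}P^{\gamma+1}$, and both have $p$-derivative $-\frac2{\gamma+1}P^\gamma$. Hence $\psi$ is $C^{1,1}_{\rm loc}$ away from the origin. We compute
$$
f:=\frac{\det D^2_{x'}\psi}{-\psi_{pp}}
$$
in the two regions, using $\sigma d=\gamma-1$.

In $\{|p|>P\}$, set $\tau:=\frac\sigma2r^2|p|^{\sigma-\gamma-1}$. By \eqref{P}, $\tau\in[0,T)$. We have
$$
D^2_{x'}\psi=|p|^\sigma\,{\rm Id},\qquad-\psi_{pp}=|p|^{\gamma-1}\big(\gamma+(1-\sigma)\tau\big).
$$
Since $1\le\gamma-\sigma\le\gamma+(1-\sigma)\tau\le\gamma+T$, we get
\begin{equation}\label{fout}
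\frac1{\gamma+T}\le f\le1\quad\text{in }\{|p|>P\}.
\end{equation}

In $\{|p|<P\}$, set $\zeta:=p^2/P^2\in[0,1)$. The functions $P^{\gamma+1}$ and $P^{\gamma-1}$ are constant multiples of $r^{2/(1-t)}$ and $r^{2T/(1-t)}$. Using \eqref{P}, we find
$$
\frac{\psi_r}r=P^\sigma\frac{1-t\zeta}{1-t},\qquad\psi_{rr}=P^\sigma\frac J{(1-t)^2},\qquad-\psi_{pp}=\frac{2P^{\gamma-1}}{\gamma+1},
$$
where $J:=1+t-t\zeta(2T-1+t)$. Therefore
$$
f=\frac{\gamma+1}2\,\frac{(1-t\zeta)^{d-1}J}{(1-t)^{d+1}}.
$$
From $-1\le2T-1+t\le1+t$ we get $(1+t)(1-t\zeta)\le J\le1+t+t\zeta$. Since $d\ge2$,
$$
(1+t)(1-t)^d\le(1-t\zeta)^{d-1}J\le(1-t\zeta)(1+t+t\zeta)\le1+t.
$$
Thus
\begin{equation}\label{fin}
1\le f\le\frac{\gamma+1}2\,\frac{1+t}{(1-t)^{d+1}}\quad\text{in }\{|p|<P\}.
\end{equation}
These formulas also show that $\psi\in C^1(\R^n)$, and that $\psi$ is strictly convex in $x'$ and strictly concave in $p$.

\smallskip
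\noindent\emph{Step 2: the solution.} Set
$$
u(x',x_n):=\max_{p\in\R}\big(px_n+\psi(x',p)\big).
$$
The maximum is attained at a unique $p$, characterized by $x_n=-\psi_p(x',p)$. So $u$ is convex and $C^1$, and $\nabla u=\Psi_2\circ\Psi_1^{-1}$, where
$$
\Psi_1(x',p):=(x',-\psi_p),\qquad\Psi_2(x',p):=(\nabla_{x'}\psi,p).
$$
The map $\Psi_1$ is a homeomorphism of $\R^n$, and $\Psi_2$ is injective. Hence $\nabla u$ is injective and $u$ is strictly convex.

Both maps are locally Lipschitz away from the origin. By the area formula, for every Borel set $E$,
$$
|E|=\int_{\Psi_1^{-1}(E)}(-\psi_{pp}),\qquad|\nabla u(E)|=\int_{\Psi_1^{-1}(E)}\det D^2_{x'}\psi.
$$
By \eqref{fout} and \eqref{fin}, $u$ is an Alexandrov solution of \eqref{MA} with
$$
\lambda=\frac1{\gamma+T},\qquad\Lambda=\frac{\gamma+1}2\,\frac{1+t}{(1-t)^{d+1}}.
$$
Moreover $u(x)\ge\psi(x',0)\ge0$. Since $\psi(0,p)=-|p|^{\gamma+1}/(\gamma+1)$, we have $u(0,x_n)=\frac\gamma{\gamma+1}|x_n|^{1+1/\gamma}$.

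\smallskip
\noindent\emph{Step 3: the ratio.} Using $\gamma=(1+T)/(1-T)$, we obtain
$$
\frac\Lambda\lambda=\gamma^2F(T),\qquad F(T):=\frac{1+2T-T^2}{(1+T)^2}\cdot\frac{1+T/d}{(1-T/d)^{d+1}}.
$$
On $[0,1]$, the logarithmic derivative of the second factor is $\frac1{d+T}+\frac{d+1}{d-T}$, which lies between $1$ and $4$. The lower bound gives
$$
(\log F)'\ge\frac{2(1-T)}{1+2T-T^2}-\frac2{1+T}+1=(1-T)\Big(\frac2{1+2T-T^2}-\frac1{1+T}\Big)\ge0,
$$
so $F(T)\le F(1)=c_n^2$. The first factor of $F$ is at most $1$, so the upper bound gives $\log F(T)\le4T\le2\log\gamma$. Hence $\Lambda/\lambda\le\min\{c_n^2\gamma^2,\gamma^4\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
The lower bounds are Theorem \ref{t.reg} and Proposition \ref{p.liou}. For the upper bounds, apply Theorem \ref{t.ex} with
$$
\gamma:=\max\big\{c_n^{-1}(\Lambda/\lambda)^{1/2},\ (\Lambda/\lambda)^{1/4}\big\}>1.
$$
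Then $\min\{c_n^2\gamma^2,\gamma^4\}\le\Lambda/\lambda$. So a positive multiple of the example solves \eqref{MA} in $\R^n$ with the given constants. On the $x_n$-axis it is a multiple of $|x_n|^{1+1/\gamma}$. Its behavior at the origin gives $\alpha^*\le1/\gamma$, and its behavior at infinity gives $k^*\le1/\gamma$.
\end{proof}

\end{document}
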